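# Blair's conjecture for closed contact metric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed contact metric manifold of nonpositive sectional curvature is three-dimensional and flat, as conjectured by Blair. The same holds for complete metrics whose curvature tensor is bounded together with all its derivatives. We also prove a pointwise obstruction: in dimension at least five, every point of a contact metric manifold carries a complex plane of complex sectional curvature exactly 1.

## 1. Introduction

Manifolds are smooth and connected. A *contact metric structure* on $M^{2n+1}$ consists of a contact form $\eta$ with Reeb field $\xi$, a Riemannian metric $g=\langle\cdot,\cdot\rangle$, and an endomorphism $\varphi$, such that
$$\eta=\langle\xi,\cdot\rangle,\qquad \varphi^2=-I+\eta\otimes\xi,\qquad d\eta(U,V)=2\langle U,\varphi V\rangle .$$
Put $D=\ker\eta$ and $h=\frac12\mathcal L_\xi\varphi$. Euclidean $\mathbb R^3$ with $\eta_0=\cos 2z\,dx+\sin 2z\,dy$ is an example, and it descends to a flat torus.

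Blair conjectured that no nonflat contact metric has sectional curvature $K\le0$ [B3, p. 99]. Krouglov [K] gave a local counterexample, so a global hypothesis is needed. The conjecture for closed manifolds is also recorded in [EKM]. The main previous results are the following.

* In dimension at least 5 there are no flat contact metrics (Blair [B1]), and constant curvature must equal 1 (Olszak [O]).
* If $R(\cdot,\cdot)\xi=0$, the metric is flat for $n=1$ and locally $\mathbb R^{n+1}\times S^n(4)$ for $n\ge2$ (Blair [B2]).
* Strictly negative curvature is impossible on a closed manifold, by Zeghib's work on geodesic foliations [Z].
* The conjecture holds for homogeneous contact metric structures (Lotta [L]).
* It holds in dimension 3 if $D$ is not a sum of two line bundles (Krouglov [K], Perrone [P]), and for bicontact metric 3-manifolds [P].

To my knowledge, the closed case was open in every dimension, including three. We settle it in a stronger form.

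**Theorem A.** *Let $M$ be a complete contact metric manifold with $K\le0$. Suppose that $M$ is closed or, more generally, that $\sup|\nabla^jR|<\infty$ for every $j\ge0$. Then $M$ is three-dimensional and flat, and its universal cover is Euclidean $(\mathbb R^3,\eta_0)$.*

The hypotheses involve only the metric. For example, they cover all complete locally homogeneous metrics, with no invariance assumption on $\eta$.

The proof uses two local results. Extend $g$ and $R$ complex-multilinearly. The *complex sectional curvature* of a complex plane with unitary basis $V,Z$ is $\langle R(V,Z)\bar Z,\bar V\rangle$.

**Theorem B.** *At every point of a contact metric manifold of dimension at least 5, some complex plane has complex sectional curvature 1.*

Consequently the curvature operator cannot be nonpositive even at one point. Nor can the sectional curvature be negatively $\frac14$-pinched at a point, since that implies nonpositive complex sectional curvature [He].

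**Theorem C.** *Let $M^{2n+1}$ be a contact metric manifold with $K\le0$, not necessarily complete.*

1. *If $n\ge2$, then $h^2>I$ on $D$ at every point.*
2. *If $n=1$, then either $h^2>I$ on $D$ at every point, or $g$ is flat. If in addition $M$ is complete and has finite volume, then $g$ is flat.*

I do not settle the general complete case with unbounded geometry.

**Method and credits.** Cappelletti Montano and Di Terlizzi [CD] study contact metric $(\kappa,\mu)$-spaces through the two Legendrian eigenbundles of $h$. The hypothesis $K\le0$ gives such a splitting without any nullity condition, because it forces $h^2\ge I$. Sections 4 and 5 show that, in bounded geometry, this inequality is uniformly strict unless $g$ is flat. Section 6 shows that uniform strictness makes the Reeb flow hyperbolic, and obtains a contradiction on the sphere at infinity.

The identity behind Theorem B is a contact form of Gray's almost Kähler identity [G]; see [W] for related identities. Section 6 is in the spirit of [Z] and of Ballmann's treatment of rank one geodesics [Ba]. The link between curvature and Anosov Reeb flows in dimension three appears in [Ho].

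## 2. Preliminaries

### 2.1. Basic identities

Write $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$ and
$$R(U,V,W,Z)=\langle R(U,V)W,Z\rangle,\qquad k(U,V)=R(U,V,U,V).$$
Thus $K\le0$ means $k\ge0$. We use the Bianchi identity in the form
$$R(V,W,Z,Z')=R(V,Z,W,Z')-R(V,Z',W,Z).\tag{2.1}$$

The following facts are standard [B3]. The tensor $h$ is symmetric, $h\xi=0$, $h\varphi=-\varphi h$, $\nabla_\xi\varphi=0$, and
$$A:=\nabla\xi=-\varphi+S,\qquad S:=-\varphi h.$$
Here $S$ is symmetric, trace-free, and anticommutes with $\varphi$. The adjoint of $A$ is $A^*=\varphi(I-h)$. Reeb orbits are geodesics, and $\operatorname{div}\xi=0$.

On $D$ put
$$P:=A^2=S^2-I=h^2-I.$$
By the definition of curvature,
$$R(U,V)\xi=(\nabla_UA)V-(\nabla_VA)U.\tag{2.2}$$
For $U\in D$ this gives
$$R(\xi,U)\xi=(\nabla_\xi S)U+PU.\tag{2.3}$$
Since $\nabla_\xi S$ anticommutes with $\varphi$,
$$k(\xi,U)+k(\xi,\varphi U)=2\langle PU,U\rangle.\tag{2.4}$$
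So $K\le0$ implies $P\ge0$. In that case $D=D_+\oplus D_-$, where $D_\pm$ are the smooth positive and negative spectral bundles of $h$, and $\varphi D_+=D_-$.

### 2.2. The derivative of $\varphi$

Let $D^{1,0}$ and $D^{0,1}$ be the $\pm i$-eigenbundles of $\varphi$. The tensor $t(U,V,W)=\langle(\nabla_U\varphi)V,W\rangle$ is skew in $V,W$. Its cyclic sum vanishes because $d\eta$ is closed. For sections $V,W$ of $D^{1,0}$,
$$t(U,V,\bar W)=0,\qquad t(U,V,W)=2i\langle\nabla_UV,W\rangle .$$
The cyclic identity then gives $t(U,V,W)=0$ for $U\in D^{0,1}$. Hence $t|_D$ has type $(3,0)+(0,3)$. In particular,
$$(\nabla_U\varphi)U+(\nabla_{\varphi U}\varphi)\varphi U\in\mathbb R\xi\qquad(U\in D).\tag{2.5}$$
Also $t(U,U,\xi)=\langle U+hU,U\rangle$ for $U\in D$. Taking traces gives $\operatorname{div}\varphi=2n\xi$. Thus the Hodge Laplacian satisfies
$$\Delta\eta=4n\,\eta.\tag{2.6}$$

### 2.3. Subspaces of zero curvature

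**Lemma 2.1.** *Suppose that $K\le0$ at $p$ and that $k$ vanishes on a subspace $\Pi\subset T_pM$. Then:*

* (a) *$R(V,W)V'=0$ for $V,W,V'\in\Pi$.*
* (b) *For $V,W\in\Pi$ and $Z,Z'\in T_pM$,*
$$\big(2R(V,Z,W,Z')-R(V,Z',W,Z)\big)^2\le k(V,Z)\,k(W,Z').$$
* (c) *$R(V,Z,\bar Z,\bar V)\le0$ for $V\in\Pi\otimes\mathbb C$ and $Z\in T_pM\otimes\mathbb C$.*

*Proof.* The polynomial $k(V+sZ',W+sZ)$ is nonnegative and vanishes at $s=0$. Its linear term therefore vanishes, which gives $R(V,W)W=0$. So $R(V,W)V'$ is alternating on $\Pi$, and the Bianchi identity gives (a).

Define a symmetric bilinear form on $\Pi\otimes T_pM$ by
$$\mathcal B(V\otimes Z,W\otimes Z')=2R(V,Z,W,Z')-R(V,Z',W,Z).$$
The quadratic coefficient of our polynomial is
$$k(V,Z)+k(W,Z')-2R(V,W,Z,Z')-2R(V,Z,W,Z').$$
By (2.1), this equals $\mathcal B(\theta,\theta)$ for $\theta=V\otimes Z-W\otimes Z'$. So $\mathcal B$ is nonnegative on tensors of rank at most two, which gives (b).

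For complex $V,Z$, the real and imaginary parts of $V\otimes Z$ have rank at most two. Hence
$$3R(V,Z,\bar V,\bar Z)=2\mathcal B(V\otimes Z,\bar V\otimes\bar Z)+\mathcal B(V\otimes\bar Z,\bar V\otimes Z)\ge0.\qquad\blacksquare$$

### 2.4. Adapted frames

Assume $K\le0$. For a local unit section $Y$ of $D_+$, put
$$X=\varphi Y,\qquad \lambda=\langle hY,Y\rangle\ge1,\qquad \omega(U)=\langle\nabla_UY,X\rangle,$$
$$k_0=k(Y,X),\qquad \rho_1=R(Y,X,\xi,Y),\qquad \rho_2=R(Y,X,\xi,X).$$
The definition of curvature gives
$$k_0=Y\omega(X)-X\omega(Y)-\omega([Y,X])+\langle\nabla_YY,\nabla_XX\rangle-\langle\nabla_XY,\nabla_YX\rangle.\tag{2.7}$$
Cauchy–Schwarz for the nonnegative quadratic forms $k(\cdot,Y)$ and $k(\cdot,X)$ gives
$$\rho_1^2\le k_0\,k(\xi,Y),\qquad \rho_2^2\le k_0\,k(\xi,X).\tag{2.8}$$

Suppose that $hY=\lambda Y$. Then
$$AY=-(\lambda+1)X,\quad AX=-(\lambda-1)Y,\quad A^*Y=-(\lambda-1)X,\quad A^*X=-(\lambda+1)Y.\tag{2.9}$$
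Insert these in $\langle(\nabla_UA)V,W\rangle=U\langle AV,W\rangle-\langle\nabla_UV,A^*W\rangle-\langle AV,\nabla_UW\rangle$ to get
$$\begin{aligned}\langle(\nabla_UA)Y,Y\rangle&=-\langle(\nabla_UA)X,X\rangle=2\lambda\,\omega(U),\\ \langle(\nabla_UA)Y,X\rangle&=\langle(\nabla_UA)X,Y\rangle=-U\lambda.\end{aligned}\tag{2.10}$$
By (2.2),
$$\rho_1=-Y\lambda-2\lambda\,\omega(X),\qquad \rho_2=X\lambda-2\lambda\,\omega(Y).\tag{2.11}$$

Write $O_j$ for a smooth term vanishing to order $j$ at a given point. If only $hY-\lambda Y=O_2$, then (2.9)–(2.11) hold up to $O_2$. Indeed, the four products $\langle AV,W\rangle$ with $V,W\in\{Y,X\}$ still have exactly the values given by (2.9), so no error term is differentiated.

### 2.5. Limits

Call $M$ *bounded* if it is complete and simply connected, $K\le0$, and every $\nabla^jR$ is bounded. Normal coordinates are then global. On a ball of fixed radius, the metric coefficients have $C^j$ bounds independent of the centre. By (2.6), $|\eta|=1$ and interior elliptic estimates, all covariant derivatives of $\xi$, $\varphi$ and $h$ are bounded too.

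Given points $x_j\in M$, a subsequence of the structures, written in normal coordinates at $x_j$, therefore converges smoothly on compact sets. We call the result a *limit of $M$*. It is again a bounded contact metric manifold. Distances, geodesics and Reeb orbits pass to the limit. If $M$ covers a closed contact metric manifold, a limit is just $M$ with a new base point.

## 3. Proof of Theorem B

No curvature assumption is made in this section. For $U,Z\in D^{1,0}$, let $N(U,Z)$ be the $D^{0,1}$-component of $[U,Z]$. This is a tensor. Note that $S$ exchanges $D^{1,0}$ and $D^{0,1}$. Norms of complex tensors are Hermitian.

**Proposition 3.1.** *For $U,Z,W\in D^{1,0}$, $s\in\mathbb C$ and $V=U+s\xi$,*
$$R(U,Z,\xi,\bar W)=-\langle SN(U,Z),\bar W\rangle,\tag{3.1}$$
$$R(V,Z,\bar Z,\bar V)=|V\wedge Z|^2-|N(U,Z)-sSZ|^2.\tag{3.2}$$

*Proof.* Extend the vectors to sections of $D^{1,0}$, and write $N=N(U,Z)$. The bracket $[U,Z]$ has no $\xi$-component. By §2.2, $\nabla_U\bar W$ lies in $D^{0,1}\oplus\mathbb C\xi$. Its $\xi$-component is $-\langle AU,\bar W\rangle=i\langle U,\bar W\rangle$. Therefore
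$$\langle\nabla_U(AZ),\bar W\rangle=-iU\langle Z,\bar W\rangle+i\langle Z,\nabla_U\bar W\rangle=-i\langle\nabla_UZ,\bar W\rangle .$$
Antisymmetrizing in $U,Z$ and subtracting $\langle A[U,Z],\bar W\rangle$ gives (3.1).

The same description of $\nabla_U\bar W$ gives
$$\langle\nabla_U\nabla_Z\bar Z,\bar U\rangle=|U|^2|Z|^2,\qquad \langle\nabla_Z\nabla_U\bar Z,\bar U\rangle=|\langle U,\bar Z\rangle|^2.$$
The cyclic identity of §2.2 gives $\langle N,W\rangle=\langle\nabla_WZ,U\rangle$. Hence
$$\langle\nabla_{[U,Z]}\bar Z,\bar U\rangle=\overline{\langle\nabla_{\bar N}Z,U\rangle}=|N|^2 .$$
Thus $R(U,Z,\bar Z,\bar U)=|U\wedge Z|^2-|N|^2$. By (3.1) and (2.3),
$$R(U,Z,\bar Z,\xi)=\langle N,\overline{SZ}\rangle,\qquad R(\xi,Z,\bar Z,\xi)=|Z|^2-|SZ|^2.$$
Expanding the left side of (3.2) now proves it. $\blacksquare$

Define a linear map
$$\Lambda^2(D^{1,0}_p\oplus\mathbb C\xi)\to D_p^{0,1},\qquad U\wedge Z\mapsto N(U,Z),\quad \xi\wedge Z\mapsto-SZ.$$
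Its kernel has codimension at most $n$. The decomposable bivectors form a projective variety of dimension $2n-2$, and $2n-2\ge n$ when $n\ge2$. So the kernel contains a nonzero decomposable bivector. It can be written as $(U+s\xi)\wedge Z$, and by (3.2) its plane has curvature 1. This proves Theorem B. $\blacksquare$

## 4. Proof of Theorem C(1)

The main step is a second-order argument at a point where $P$ is singular.

**Lemma 4.1.** *Suppose that $K\le0$ near $p$, and that $Y\in D_p$ is a unit vector with $hY=Y$. Then $k$ vanishes on $\operatorname{span}(\xi,Y,\varphi Y)$.*

*Proof.* Put $X=\varphi Y$. By (2.4), $k(\xi,V)=0$ for all $V\in\operatorname{span}(Y,X)$. On a three-dimensional space, $k$ is a nonnegative quadratic form on bivectors. It therefore suffices to prove that $k_0=k(Y,X)$ vanishes at $p$.

*Step 1: the frame.* In an orthonormal trivialization of $D_+$, the operator $h-I$ is a nonnegative symmetric matrix function $G$. For $V\in\ker G(p)$, the function $\langle GV,V\rangle$ has a minimum at $p$. By polarization, $\partial_iG(p)Y$ is orthogonal to $\ker G(p)$, so it lies in the image of $G(p)$. We can therefore extend $Y$ to a unit section of $D_+$ with $(h-I)Y=O_2$. In the notation of §2.4,
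$$\lambda=1+O_2,\qquad \langle PY,Y\rangle=2(\lambda-1)+O_4.$$

*Step 2: the derivative terms in (2.7).* By (2.8) and (2.4),
$$\rho_1^2+\rho_2^2\le4k_0(\lambda-1)+O_4 .$$
Let $q\ge0$ be the Hessian of $\lambda$ at $p$. Then $\rho_i(p)=0$, and at $p$,
$$|U\rho_i|\le\sqrt{2k_0\,q(U,U)}\le q(U,U)+\tfrac12k_0 .$$
From now on everything is evaluated at $p$. Equation (2.11) gives $\omega(Y)=\omega(X)=0$. Differentiating it gives
$$Y\omega(X)-X\omega(Y)=\tfrac12\big(-q(Y,Y)-Y\rho_1-q(X,X)+X\rho_2\big)\le\tfrac12k_0 .$$
Also $\omega(\xi)=0$, by (2.3) and (2.10).

Let $H$ be the orthogonal complement of $\operatorname{span}(Y,X)$ in $D_p$. It is invariant under $\varphi$ and $h$. We have
$$\nabla_YY=\alpha,\quad \nabla_YX=\beta+2\xi,\quad \nabla_XY=\gamma,\quad \nabla_XX=\delta$$
with $\alpha,\beta,\gamma,\delta\in H$. Put $\zeta=\beta-\gamma$. Then (2.7) gives
$$k_0\le\tfrac12k_0+\langle\alpha,\delta\rangle-\langle\beta,\gamma\rangle-\omega(\zeta).\tag{4.1}$$

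*Step 3: expressing the remaining terms through $\zeta$.* Lemma 2.1(a) gives $R(V,Z,\xi,V)=0$ for $V\in\operatorname{span}(Y,X)$. So there is $w\in H$ with
$$R(Y,Z,\xi,X)=-R(X,Z,\xi,Y)=\langle w,Z\rangle\qquad(Z\in H).$$
For $V,W\in\{Y,X\}$ and $Z\in H$, equation (2.2) reads
$$R(V,Z,\xi,W)=\langle Z,\nabla_V(A^*W)-A^*\nabla_VW\rangle-\langle(\nabla_ZA)V,W\rangle .$$
Here $A^*Y=O_2$ and $A^*X=-2Y+O_2$. Using (2.10), the four choices of $(V,W)$ give
$$\langle A^*\alpha,Z\rangle=-2\omega(Z),\qquad \langle2\gamma+A^*\delta,Z\rangle=2\omega(Z),$$
$$A^*\gamma=w,\qquad 2\alpha+A^*\beta=-w.$$
Hence $2\gamma=-A^*(\alpha+\delta)$ and $2\alpha=-A^*(\beta+\gamma)$. Moreover, (2.5) gives $\alpha+\delta=-\varphi\zeta$. Using $A^*=\varphi(I-h)$, we solve successively:
$$\gamma=-\tfrac12(I+h)\zeta,\qquad \beta=\tfrac12(I-h)\zeta,$$
$$\alpha=\tfrac12\varphi(I-h)h\zeta,\qquad \delta=-\tfrac12\varphi(I+h)(2I-h)\zeta,$$
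$$w=\tfrac12\varphi P\zeta,\qquad \omega(\zeta)=-\tfrac14\langle Ph\zeta,\zeta\rangle .$$
The operator $P\ge0$ commutes with $h$, and $3x-x^2-1\le\frac54$ for all real $x$. Therefore
$$\langle\alpha,\delta\rangle-\langle\beta,\gamma\rangle-\omega(\zeta)=\tfrac14\big\langle P(3h-h^2-I)\zeta,\zeta\big\rangle\le\tfrac5{16}\langle P\zeta,\zeta\rangle.\tag{4.2}$$

*Step 4: bounding $\zeta$.* For $Z\in H$ we have $R(\xi,X,Y,Z)=\langle w,Z\rangle$, and (2.1) gives $R(\xi,Z,Y,X)=2\langle w,Z\rangle$. Apply Lemma 2.1(b) with $V=\xi$, $W=Y$ and $Z'=X$, and then (2.4):
$$9\langle w,Z\rangle^2\le k_0\,k(\xi,Z)\le2k_0\langle PZ,Z\rangle .$$
Taking $Z=\varphi\zeta$ gives $\langle P\zeta,\zeta\rangle\le\frac89k_0$. Now (4.1) and (4.2) give
$$0\le k_0\le\left(\tfrac12+\tfrac5{18}\right)k_0=\tfrac79k_0 .$$
So $k_0=0$. $\blacksquare$

*Proof of Theorem C(1).* Suppose that $P$ is singular at $p$. Since $h$ anticommutes with $\varphi$, there is a unit $Y\in D_p$ with $hY=Y$. By Lemma 4.1, we may apply Lemma 2.1 to $\Pi=\operatorname{span}(\xi,Y,\varphi Y)$.

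Put $E=Y-i\varphi Y$, so that $S^2\bar E=\bar E$. Consider the complex-linear endomorphism $Z\mapsto S^{-1}N(E,Z)$ of $D^{1,0}_p$. By (3.1) and Lemma 2.1(a),
$$\langle S^{-1}N(E,Z),\bar E\rangle=\langle SN(E,Z),\bar E\rangle=-R(\xi,\bar E,E,Z)=0.$$
So it preserves the Hermitian complement of $E$, which is nonzero because $n\ge2$. Choose an eigenvector $Z$ in that complement, so that $N(E,Z)=sSZ$ for some $s\in\mathbb C$.

For $V=E+s\xi\in\Pi\otimes\mathbb C$, equation (3.2) gives $R(V,Z,\bar Z,\bar V)=|V\wedge Z|^2>0$. This contradicts Lemma 2.1(c). $\blacksquare$

## 5. Dimension three

Let $n=1$ and $K\le0$. The frame of §2.4 is unique up to sign and satisfies $hY=\lambda Y$.

### 5.1. A divergence identity

Put
$$u=\lambda-1\ge0,\qquad \sigma=u+\omega(\xi),\qquad \tau=u-\omega(\xi),$$
$$z_1=\operatorname{div}Y=\omega(X),\qquad z_2=\operatorname{div}X=-\omega(Y),\qquad Z=z_1Y+z_2X.$$
The functions $u,\sigma,\tau$ and the vector field $Z$ are globally defined. From (2.9),
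$$\nabla_YY=-z_2X,\quad \nabla_XX=-z_1Y,\quad \nabla_XY=z_1X+u\xi,\quad \nabla_YX=z_2Y+(2+u)\xi,$$
$$[\xi,Y]=(2+\sigma)X,\qquad [\xi,X]=\tau Y.\tag{5.1}$$
By (2.3) and (2.10),
$$k(\xi,Y)=2\lambda\sigma-u^2,\qquad k(\xi,X)=2\lambda\tau-u^2,\qquad R(\xi,Y,\xi,X)=-\xi u.$$
Hence $\sigma,\tau\ge0$, with $\sigma+\tau=2u$. By (2.8) and Cauchy–Schwarz for $k(\xi,\cdot)$,
$$\rho_1^2\le2\lambda\sigma k_0,\qquad \rho_2^2\le2\lambda\tau k_0,\qquad (\xi u)^2\le4\lambda^2\sigma\tau.\tag{5.2}$$

Substitution in (2.7) gives $k_0=Yz_1+Xz_2+z_1^2+z_2^2-2\omega(\xi)-u(2+u)$. That is,
$$\operatorname{div}Z=F,\qquad F:=k_0+2\sigma+u^2\ge0.\tag{5.3}$$
If $F\equiv0$, then $u,\sigma,\tau,k_0$ all vanish and $g$ is flat. In particular, integrating (5.3) already proves the conjecture for closed 3-manifolds.

### 5.2. Proof of Theorem C(2)

By (2.11) and (5.2), the horizontal gradient of $u$ is
$$\nabla^Du=-2\lambda Z+W,\qquad W=-\rho_1Y+\rho_2X,\qquad |W|^2\le4\lambda uk_0.\tag{5.4}$$
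Let $v=u+\varepsilon$ with $\varepsilon>0$. Then $|\langle Z,W\rangle|\le\frac32\lambda|Z|^2+\frac23vk_0$, so
$$\operatorname{div}\frac Zv=\frac Fv+\frac{2\lambda|Z|^2-\langle Z,W\rangle}{v^2}\ge\frac F{3v}+\frac{|Z|^2}{2v^2}.$$
Multiply by $\psi^2$, where $\psi\in C_c^\infty(M)$, integrate by parts, and use Cauchy–Schwarz:
$$\int\psi^2\Big(\frac F{3v}+\frac{|Z|^2}{4v^2}\Big)\le4\int|\nabla\psi|^2.\tag{5.5}$$
If $M$ is complete and has finite volume, we can let $\psi\to1$ with $\int|\nabla\psi|^2\to0$. Then $F\equiv0$, and $g$ is flat.

In general, (5.2) and (5.4) give $|\nabla u|^2\le8\lambda^2(|Z|^2+uF)$. Hence
$$\int\psi^2|\nabla\log(u+\varepsilon)|^2\le128\Big(\sup_{\operatorname{supp}\psi}\lambda^2\Big)\int|\nabla\psi|^2.\tag{5.6}$$

If $u\equiv0$, then $Z=0$ by (5.4), so $F\equiv0$ and $g$ is flat. Suppose that $u\not\equiv0$. By (5.6) and the Poincaré inequality, $\log(u+\varepsilon)$ stays bounded in $W^{1,2}_{\rm loc}$ as $\varepsilon\to0$.

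Suppose also that $u(p)=0$. Since $|\xi u|\le2\lambda u$ by (5.2), $u$ vanishes along the orbit of $p$. Take cylindrical coordinates around a short segment of this orbit. Let $m_\varepsilon(r)$ be the mean of $\log(u+\varepsilon)$ on the cylinder of radius $r$. The $W^{1,2}$ bound controls $\int(m_\varepsilon^2+m_\varepsilon'^2)\,r\,dr$. So Cauchy–Schwarz gives
$$m_\varepsilon(r)\ge-C-C|\log r|^{1/2}$$
uniformly in $\varepsilon$. On the other hand, $m_\varepsilon(r)\le\log(Cr+\varepsilon)$. Taking $\varepsilon=r\to0$ gives a contradiction. Hence $u>0$ everywhere. $\blacksquare$

### 5.3. A uniform lower bound

Now let $M^3$ be bounded in the sense of §2.5. The frame $\xi,Y,X$ is then global. Since $\lambda\ge1$, the eigenvalues of $h$ are uniformly separated, so the frame has bounded derivatives of all orders.

**Lemma 5.1.** *There are constants $C$ and $\ell$ such that, for all $\psi\in C_c^\infty(M)$,*
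$$\Big|\int F\psi\Big|\le C\int F\sum_{j=1}^{\ell}|\nabla^j\psi|.$$

*Proof.* Let $\mathcal N$ be the smallest vector space of functions that

* contains every smooth $f$ with $|f|\le\text{const}\cdot F$;
* is closed under differentiation by $\xi$, $Y$ and $X$;
* is closed under multiplication by functions that are bounded with all their derivatives.

Integration by parts shows that each $f\in\mathcal N$ satisfies an estimate $|\int f\psi|\le C\int F\sum_{j=0}^{\ell}|\nabla^j\psi|$. It therefore suffices to write $F$ as the divergence of a vector field whose frame components lie in $\mathcal N$.

Write $\equiv$ for equality modulo $\mathcal N$, componentwise for vector fields. By (5.2), the functions $\sigma$, $u^2$, $\rho_1$ and $u\rho_2$ belong to $\mathcal N$. Multiplying (2.11) by $u$ shows that $uz_1,uz_2\in\mathcal N$. Consequently
$$\sigma z_i\equiv\tau z_i\equiv0,\qquad Yu\equiv-2z_1.$$
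Taking divergences in (5.1) gives
$$\xi z_1=(2+\sigma)z_2+X\sigma\equiv2z_2,\qquad \xi z_2=\tau z_1+Y(2u-\sigma)\equiv-4z_1 .$$
The Lie derivative $\mathcal L=\mathcal L_\xi$ preserves $\equiv$. Using (5.1), we compute
$$\mathcal LZ\equiv2z_2Y-2z_1X,\qquad \mathcal L^2Z\equiv-8z_1Y,$$
$$\mathcal L^3Z\equiv-16z_2Y-16z_1X,\qquad \mathcal L^4Z\equiv64z_1Y-64z_2X.$$
Thus $(\mathcal L^2+8)^2Z\equiv0$. Since $\xi$ preserves volume, (5.3) gives
$$64F=\operatorname{div}\Big((\mathcal L^2+8)^2Z-(\xi^3F+16\,\xi F)\,\xi\Big).$$
The vector field on the right has components in $\mathcal N$. $\blacksquare$

**Proposition 5.2.** *If $M^3$ is bounded and not flat, then $\inf u>0$.*

*Proof.* By Theorem C(2), $u>0$. For $r\ge1$, let $\Phi(x)=\int_{B(x,r)}F$, and let $m(x)$ be the mean of $\log u$ on $B(x,r)$.

There is $C_1\ge1$, independent of $r$, with the following property. If the metric on $B(x,6r)$ is sufficiently $C^\ell$-close to Euclidean in normal coordinates, then some $y$ with $d(x,y)\le2r$ satisfies
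$$\Phi(y)\ge\frac r{C_1}\Phi(x),\qquad |m(y)-m(x)|\le C_1.\tag{5.7}$$
For the first inequality, apply Lemma 5.1 to a cutoff equal to 1 on $B(x,r)$ and supported in $B(x,2r)$, with derivatives $O(1/r)$. Then cover $B(x,2r)$ by a bounded number of $r$-balls. For the second, (5.6) gives $\int_{B(x,3r)}|\nabla\log u|^2\le Cr$. The Poincaré inequality then bounds the mean oscillation of $\log u$ on $B(x,3r)$, independently of $r$.

Fix $r=2C_1e^{3C_1}$. There is $m_0$ such that the required closeness holds whenever $m(x)\le m_0$. Indeed, if $m(x_j)\to-\infty$, then $u$ has a zero in every limit based at the $x_j$. Every such limit is flat by Theorem C(2).

The function $\Phi$ is positive and bounded. Put $\Psi=\Phi e^{-3m}$. If $\Psi(x)\ge e^{-3m_0}\sup\Phi$, then $m(x)\le m_0$, and (5.7) provides $y$ with
$$\Psi(y)\ge2\Psi(x),\qquad \Phi(y)\ge2\Phi(x).$$
This step could then be repeated forever, contradicting the boundedness of $\Phi$. Hence $\Psi$ is bounded.

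Since $F\ge u^2$ and $\operatorname{vol}B(x,r)\ge1$, Jensen's inequality gives $\Phi\ge e^{2m}$. So $\Psi\ge e^{-m}$, and $m$ is bounded below.

Finally, if $u(x_j)\to0$, then $u$ vanishes identically in a limit based at the $x_j$, by §5.2. This forces $m(x_j)\to-\infty$ along a subsequence, a contradiction. $\blacksquare$

## 6. The sphere at infinity

**Proposition 6.1.** *No bounded contact metric manifold, of any dimension, satisfies $P\ge cI$ on $D$ for a constant $c>0$.*

Suppose that $M$ is such a manifold. Its limits satisfy the same inequality. Let $\phi_t$ be the Reeb flow. Let $x^\pm\in\partial_\infty M$ be the endpoints of the geodesic $t\mapsto\phi_tx$; they depend continuously on $x$. Put
$$\Lambda^\pm=\{x^\pm:x\in M\},$$
and fix $o\in M$.

We use two standard facts about Hadamard manifolds [BH, II.2.13 and II.9.3]. Two geodesic lines at bounded distance bound a flat strip. In a triangle with one ideal vertex, the two other angles have sum at most $\pi$, with equality only if the triangle is flat.

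### Step 1. No Reeb orbit in $M$ or in a limit bounds a flat strip

Otherwise there would be a parallel unit field $w\perp\xi$ along the orbit with $k(\xi,w)=0$. By (2.3), $\frac d{dt}\langle Sw,w\rangle\le-c$ for all $t$. This is impossible because $S$ is bounded.

### Step 2. Asymptotic orbits converge, and $\Lambda^+\cap\Lambda^-=\emptyset$

Let a ray $\alpha$ be asymptotic to either half of an orbit $\gamma$. The function $d(\alpha(t),\gamma(\mathbb R))$ is convex and bounded, so it has a limit $d_0$. In a limit of $M$ based at the points $\alpha(j)$, we obtain a geodesic line at constant distance $d_0$ from a Reeb orbit. By Step 1, $d_0=0$.

If $x^+=y^-$, this construction produces a geodesic that is a Reeb orbit with both orientations, which is absurd.

### Step 3. Distant orbits subtend small angles

*If $\gamma_j$ are orbits with $d(o,\gamma_j)\to\infty$, then $\angle_o(\gamma_j^-,\gamma_j^+)\to0$.*

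Let $\gamma_j(0)$ be the point of $\gamma_j$ nearest to $o$, and put $\theta_j(t)=\angle_{\gamma_j(t)}(o,\gamma_j^-)$. Then $\theta_j(0)=\pi/2$, and $\theta_j$ is nonincreasing by convexity of distance.

Given $\varepsilon>0$, we claim that there is $T$ with $\theta_j(T)\le\varepsilon$ for all large $j$. If not, then along a subsequence $\theta_j(T_j)>\varepsilon$ for some $T_j\to\infty$. By monotonicity, $[0,T_j]$ contains intervals of length tending to infinity on which the oscillation of $\theta_j$ tends to zero. Take a limit of $M$ based at their midpoints.

In this limit, $\gamma_j$ becomes an orbit $\gamma$ and $o$ becomes an ideal point $q$. The angle $\angle_{\gamma(t)}(q,\gamma^-)$ is a constant in $[\varepsilon,\pi/2]$. So every triangle with vertices $\gamma(s),\gamma(t),q$ is flat, and $\gamma$ bounds a flat half-plane. This contradicts Step 1 and proves the claim.

The angle sum inequality now gives $\angle_o(\gamma_j(T),\gamma_j^+)\le\varepsilon$. Triangle comparison gives $\angle_o(\gamma_j(0),\gamma_j(T))\to0$. The negative end is treated in the same way.

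We will use the following consequence:

> $(*)$ If $a\ne b$, $b_j\to b$, and each pair $(a,b_j)$ is joined by an orbit, then so is $(a,b)$. The same holds with the two ends exchanged.

Indeed, these orbits meet a fixed ball, so a subsequence converges.

### Step 4. Local product structure

*There is $\varepsilon_0>0$ such that, if $d(x,y)<\varepsilon_0$, some orbit runs from $x^-$ to $y^+$.*

This is the usual shadowing argument, based on the quadratic form criterion for hyperbolicity [Co]. We include it because $M$ need not have a compact quotient.

In a parallel frame along an orbit, the linearized flow on $D$ is $\dot v=Av$. Put $Q=\langle Sv,v\rangle=\frac12\frac d{dt}|v|^2$. The Jacobi equation gives
$$\dot Q=|Av|^2+k(\xi,v)\ge c_1|v|^2\tag{6.1}$$
for some $c_1>0$, because $A$ is bounded and $A^2\ge cI$. The form $Q$ is bounded and has signature $(n,n)$.

Choose a unit speed curve $\alpha$ that follows the orbit of $x$ for $t\le-1$ and the orbit of $y$ for $t\ge1$. For small $\varepsilon_0$, it can be taken arbitrarily $C^3$-close to the orbit of $x$ on $[-1,1]$. Use Fermi coordinates on a tube of fixed radius about $\alpha$. There, orbits are graphs of solutions of
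$$\dot v=f(t)+\tilde A(t)v+E(t,v),\tag{6.2}$$
where $|E|\le C|v|^2$, $|\partial_vE|\le C|v|$, and $\sup|f|\to0$ as $\varepsilon_0\to0$. All bounds are uniform in $x$ and $y$. Restrict $Q$ to the normal spaces of $\alpha$. For small $\varepsilon_0$, inequality (6.1) holds for $\dot v=\tilde Av$ with $c_1/2$ in place of $c_1$.

Consider the solutions of this linear equation whose value at time $T$ lies in a given maximal negative subspace of $Q$. They satisfy $Q\le0$ for $t\le T$. Letting $T\to\infty$, we obtain an $n$-dimensional space $E^s$ of solutions with $Q\le0$ for all time. On $E^s$,
$$C|v(t)|^2\ge-Q(t)\ge\int_t^{t+1}\dot Q\ge c_2|v(t)|^2 .$$
Together with (6.1), this gives uniform exponential decay in forward time. Similarly, there is an $n$-dimensional space $E^u$ on which $Q\ge c_2|v|^2$ and which decays in backward time. These bounds on $Q$ keep the angle between $E^s$ and $E^u$ away from zero.

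By variation of constants, $\frac d{dt}-\tilde A$ therefore has a uniformly bounded inverse on bounded continuous functions. For small $\varepsilon_0$, the contraction principle gives a small solution of (6.2) defined on all of $\mathbb R$. The corresponding orbit stays near $\alpha$, so it runs from $x^-$ to $y^+$.

### Step 5. Every pair in $\Lambda^-\times\Lambda^+$ is joined by an orbit

Fix $a\in\Lambda^-$, and let
$$\Omega=\{y\in M:\text{some orbit runs from }a\text{ to }y^+\}.$$
This set is nonempty. It is closed by $(*)$, since $y^+\ne a$ for every $y$ by Step 2.

To see that it is open, take $y\in\Omega$ and $z$ with $z^-=a$ and $z^+=y^+$. By Step 2, there are $s,t$ with $d(\phi_sz,\phi_ty)<\varepsilon_0$. This inequality persists for all $y'$ near $y$, and Step 4 then gives $y'\in\Omega$. Hence $\Omega=M$.

### Step 6. The contradiction

The set $\Lambda^-$ has at least two points. Otherwise convexity would make $d(\phi_tx,\phi_ty)$ nondecreasing for all $x,y$, and so $S\ge0$. This is impossible because $S|_D$ is trace-free and invertible.

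Given $b\in\overline{\Lambda^+}$, choose $a\in\Lambda^-$ with $a\ne b$. Step 5 and $(*)$ show that $b\in\Lambda^+$. Thus $\Lambda^+$ is compact, and by symmetry so is $\Lambda^-$.

These two compact sets are disjoint. By Step 3, all orbits therefore meet one ball $B(o,r)$. Since distance from $o$ is convex along orbits, $\xi$ is nowhere tangent to the sphere of radius $r+1$ about $o$. That sphere is connected, so the flux of $\xi$ through it is nonzero. This contradicts $\operatorname{div}\xi=0$ and proves Proposition 6.1. $\blacksquare$

## 7. Proof of Theorem A

Pass to the universal cover, which is bounded in the sense of §2.5.

Suppose that $n\ge2$. If the least eigenvalue of $P$ had infimum zero, then $P$ would be singular at the base point of some limit. This contradicts Theorem C(1). Hence $P\ge cI$ for some $c>0$, which contradicts Proposition 6.1. So $n=1$.

If $g$ were not flat, Proposition 5.2 would give $P=u(2+u)I\ge cI$ for some $c>0$. This again contradicts Proposition 6.1. So $g$ is flat.

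Finally, flatness gives $u=0$ by (2.4). Then $\sigma=\tau=0$ and $Z=0$, so $\omega=0$. Thus $Y$ is parallel, and
$$\nabla_U\xi=-2\langle U,Y\rangle X,\qquad \nabla_UX=2\langle U,Y\rangle\xi .$$
Choose Euclidean coordinates with $(\partial_x,\partial_y,\partial_z)=(\xi,-X,Y)$ at the origin. Integrating these equations gives $\eta=\cos2z\,dx+\sin2z\,dy$. $\blacksquare$

## References

[Ba] W. Ballmann, *Lectures on Spaces of Nonpositive Curvature*, Birkhäuser, 1995.

[B1] D. E. Blair, On the non-existence of flat contact metric structures, *Tôhoku Math. J.* 28 (1976), 373–379.

[B2] D. E. Blair, Two remarks on contact metric structures, *Tôhoku Math. J.* 29 (1977), 319–324.

[B3] D. E. Blair, *Riemannian Geometry of Contact and Symplectic Manifolds*, Progress in Mathematics 203, Birkhäuser, 2002.

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

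[CD] B. Cappelletti Montano and L. Di Terlizzi, Geometric structures associated with a contact metric $(\kappa,\mu)$-space, arXiv, March 2010.

[Co] W. A. Coppel, *Dichotomies in Stability Theory*, Lecture Notes in Mathematics 629, Springer, 1978.

[EKM] J. B. Etnyre, R. Komendarczyk and P. Massot, Tightness in contact metric 3-manifolds, *Invent. Math.* 188 (2012), 621–657.

[G] A. Gray, Curvature identities for Hermitian and almost Hermitian manifolds, *Tôhoku Math. J.* 28 (1976), 601–612.

[He] L. Hernández, Kähler manifolds and 1/4-pinching, *Duke Math. J.* 62 (1991), 601–611.

[Ho] S. Hozoori, Dynamics and topology of conformally Anosov contact 3-manifolds, arXiv:1908.07990.

[K] V. Krouglov, A note on the conjecture of Blair in contact Riemannian geometry, *Tohoku Math. J.* 64 (2012), 561–567.

[L] A. Lotta, Non-existence of homogeneous contact metric manifolds of non positive curvature, *Tohoku Math. J.* 62 (2010), 575–578.

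[O] Z. Olszak, On contact metric manifolds, *Tôhoku Math. J.* 31 (1979), 247–253.

[P] D. Perrone, On the Blair's conjecture for contact metric three-manifolds, *Tohoku Math. J.* 75 (2023), 527–532.

[W] J. Wełyczko, On basic curvature identities for almost (para)contact metric manifolds, arXiv:1209.4731.

[Z] A. Zeghib, Subsystems of Anosov systems, *Amer. J. Math.* 117 (1995), 1431–1448.
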